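# Exponentially growing scalar and gravitational waves on Myers–Perry black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that mode stability fails for the massless wave equation on an open set of subextremal, asymptotically flat Myers–Perry black holes in every even spacetime dimension $D\ge6$. In every even $D\ge8$ we also construct exponentially growing solutions of the linearized vacuum Einstein equations that are not pure gauge. Both results come from a geometric condition: the stationary Killing field and the horizon generator span a spacelike plane somewhere in the exterior. In odd dimensions this never happens, because all trapped null geodesics are radially unstable.

## 1. Introduction

### Previous results

On subextremal Kerr the wave equation has no growing or real modes [W, SR1], and its solutions decay [DRS]. Hintz [H] recently proved mode stability on all subextremal Kerr–de Sitter spacetimes. For five-dimensional Myers–Perry black holes [MP], Cvetič, Pope, Whiting and Zhang [CPWZ] excluded growing modes. Peters [P] proved normally hyperbolic trapping there and, assuming real mode stability, Price's law.

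It is natural to ask whether this picture holds for the whole Myers–Perry family. Numerical studies of singly spinning holes in $D=6$ found no scalar instability and suggested stability in higher dimensions [CSY, MI], although Igata [I] found stably trapped null geodesics. The known constructions of growing modes for neutral scalar fields need a mass term [SR2], an anti-de Sitter boundary [Do], or an added potential or non-vacuum deformation [Mo].

Gravitational instability at large rotation was conjectured by Emparan and Myers [EM] and has been observed numerically [DFMSE, SY]. Hollands and Ishibashi [HI] proved a canonical-energy instability criterion for extremal black holes. Collingbourne [C] constructed growing modes on the black string, which is not asymptotically flat. To my knowledge, no growing massless scalar or gravitational mode had been proved to exist on an asymptotically flat vacuum black hole.

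### New results

Let $D=2N+2$ or $D=2N+1$. A Myers–Perry black hole has a mass parameter $\mu>0$, spins $a_1,\dots,a_N\ge0$ and a horizon radius $r_+>0$. We always assume that the horizon is nondegenerate. The stationary field and the horizon generator are
$$T=\partial_t,\qquad T_H=\partial_t+\sum_j\frac{a_j}{r_+^2+a_j^2}\,\partial_{\phi_j}.$$
Consider the following condition, which is open in the parameters.

> **(E)** At some point of $\{r>r_+\}$, the vectors $T$ and $T_H$ span a spacelike 2-plane.

A *growing mode* is a nonzero smooth solution with time dependence $e^{-i\omega t}$, $\operatorname{Im}\omega>0$, which extends smoothly across the future event horizon and decays exponentially as $r\to\infty$ on $\{t=0\}$.

**Theorem 1.** *Let $D$ be even and assume (E).*

*(a) The equation $\Box_g\psi=0$ has infinitely many linearly independent growing modes.*

*(b) If two of the spins are equal, the linearized Einstein equations $\delta\mathrm{Ric}_g(h)=0$ have infinitely many linearly independent growing modes. These are transverse and traceless, and none has the form $\mathcal L_Yg$.*

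**Theorem 2.** *Let $D\ge6$ be even and fix $0<a_N\le r_+$. Then (E) holds whenever $a_1,\dots,a_{N-1}$ are sufficiently large. Hence Theorem 1(a) applies to a nonempty open set of parameters in every even $D\ge6$, and Theorem 1(b) applies in every even $D\ge8$. Explicit examples are*
$$D=6:\ a=(10,1),\ \mu=202;\qquad\quad D=8:\ a=(10,10,1),\ \mu=20402 .$$

**Corollary 3.** *In the setting of Theorem 1(a) there is $\delta>0$ with the following property. For all data in $C_c^\infty(\{t=0,\ r>r_+\})$ outside one hyperplane, the solution of $\Box_g\psi=0$ satisfies*
$$\sup_{\{t=\mathrm{const}\}}\big(|\psi|+|\partial_t\psi|\big)\ge c\,e^{\delta t}$$
*for some $c>0$. In particular, uniform boundedness and Price's law fail.*

The restriction to even dimensions is essential to this mechanism.

**Theorem 4.** *Let $D\ge5$ be odd, with arbitrary spins. Every inextendible null geodesic along which $r$ stays in a compact subset of $(r_+,\infty)$ has constant $r$. That radius is a hyperbolic equilibrium of the radial motion. In particular, (E) never holds.*

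For $D=5$, compare [NCH, P]. For completeness we also give a short proof of the hypothesis left open in [P]. See [SW] for related recent work; I claim no priority for this last statement.

**Proposition 5.** *On a subextremal five-dimensional Myers–Perry black hole, $\Box_g$ has no outgoing mode of real frequency $\omega\neq0$.*

The mechanism behind Theorem 1 is as follows. Under (E), a wave packet can have negative energy with respect to both $T$ and $T_H$. Such a packet can neither escape nor be absorbed, and leakage at either end amplifies it. This is Friedman's ergoregion instability [F] operating in the presence of a horizon. Related physical arguments were given for rotating black branes [CL] and black rings [Di]. Condition (E) requires two different nonzero spins, so there is no conflict with [CSY, MI].

Our modes have high angular frequency and very small growth rates. They differ from the axisymmetric instability proposed in [EM]. We do not decide scalar mode stability in odd $D\ge7$, and we prove no gravitational result in $D=6$.

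## 2. The metric and condition (E)

Let $\theta\in S^{D-2}\subset\mathbb R^{D-1}$ and $z_j=\theta_{2j-1}+i\theta_{2j}=|z_j|e^{i\phi_j}$. Put $e_{2j-1}=e_{2j}=a_j^2$, and $e_{2N+1}=0$ if $D$ is even. Let $\gamma=1$ for even $D$ and $\gamma=2$ for odd $D$. Define
$$d_k=r^2+e_k,\qquad \Pi=\prod_j(r^2+a_j^2),\qquad F=r^2\sum_k\frac{\theta_k^2}{d_k},$$
$$U=\Pi F,\qquad X=\Pi-\mu r^\gamma,\qquad w=\frac{\mu r^\gamma\Pi}{X}.$$
The metric is
$$g=-dt^2+\frac UX\,dr^2+g_r+\frac{\mu r^\gamma}{U}\Big(dt-\sum_ja_j|z_j|^2d\phi_j\Big)^2,\qquad g_r=\sum_kd_k\,d\theta_k^2 .$$
Here $r_+$ is the largest root of $X$, and $X'(r_+)>0$. For $\mu=0$ the metric is flat, with Cartesian coordinates $\sqrt{d_k}\,\theta_k$.

The formulas for a rank-one perturbation of a matrix show that the volume form is independent of $\mu$, and that
$$Ug^{-1}=X\partial_r^2+U(g_r^{-1}-\partial_t^2)-w\,\mathcal K^2,\qquad \mathcal K=\partial_t+\sum_j\frac{a_j}{r^2+a_j^2}\partial_{\phi_j}.\tag{1}$$
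The metric extends across the future horizon in the coordinates
$$\tilde t=t+\int\frac\Pi X\,dr,\qquad \tilde\phi_j=\phi_j+\int\frac{a_j\Pi}{(r^2+a_j^2)X}\,dr.\tag{2}$$

For $v\in\mathbb R^N$ set
$$A_v=r\sum_j\frac{|v_j|}{r^2+a_j^2},\qquad B_v=-\sum_j\frac{a_jv_j}{r^2+a_j^2},\qquad V_v=\Pi A_v^2-wB_v^2 .$$

**Lemma 6.** *Condition (E) holds if and only if there are $v\in\mathbb R^N$ and $r_0>r_+$ with $B_v(r_+)=0$ and $V_v(r_0)<0$.*

*Proof.* By openness we may work at points where all $z_j\neq0$. There the span of $\partial_t,\partial_{\phi_1},\dots,\partial_{\phi_N}$ is Lorentzian and orthogonal to the remaining coordinate directions. A plane in this span is spacelike exactly when its annihilator in the dual of the span contains a timelike covector. The annihilator of $T$ and $T_H$ consists of the covectors $v\cdot d\phi$ with $B_v(r_+)=0$. By (1),
$$Ug^{-1}(v\cdot d\phi,v\cdot d\phi)=\Pi F\sum_j\frac{v_j^2}{(r^2+a_j^2)|z_j|^2}-wB_v^2 .\tag{3}$$
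By Cauchy–Schwarz, the infimum of (3) over the sphere is $V_v(r)$. It is approached as $|z_j|^2\to|v_j|/\sum_k|v_k|$. ∎

**Proof of Theorem 2.** Write $a=a_1$, $b=a_N$, $c=r_+$, so that $\mu=\Pi(c)/c$. Since $b\le c$, we have
$$r\,\partial_r\log(\Pi/r)=\sum_j\frac{2r^2}{r^2+a_j^2}-1>0\qquad(r\ge c).$$
Thus $c$ is the largest root of $X$ and is simple. Take
$$v=\big(b(c^2+a^2),\,0,\dots,0,\,-a(c^2+b^2)\big).$$
Then $B_v(c)=0$. The inequality $V_v(r)<0$ is equivalent to $(B_v/A_v)^2>X/(\mu r)$. For fixed $r>c$, as $a_1,\dots,a_{N-1}\to\infty$,
$$\Big(\frac{B_v}{A_v}\Big)^2\to\frac{b^2(r^2-c^2)^2}{r^2(c^2+b^2)^2},\qquad \frac X{\mu r}\to\frac{c(r^2+b^2)}{r(c^2+b^2)}-1 .$$
The first limit grows quadratically in $r$ and the second linearly. Fix $r_0$ where the first exceeds the second, and apply Lemma 6.

In both examples $b=c=1$ and $a=10$. At $r_0=2$ we get $(B_v/A_v)^2=(27/47)^2>0.33$. The quantity $X/(\mu r)$ equals $116/404<0.29$ for $D=6$ and $13276/40804<0.326$ for $D=8$. ∎

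Now assume (E) and take $v,r_0$ from Lemma 6. Necessarily $B_v(r_0)\neq0$. After possibly changing the sign of $v$ and then perturbing it slightly, we have
$$B_v(r_+)>0,\qquad B_v(r_0)<0,\qquad V_v(r_0)<0.\tag{4}$$

## 3. Separation of variables

Separability is known [FKK]. We derive it in a form that gives uniform estimates.

Let $L_{kl}=\theta_k\partial_l-\theta_l\partial_k$. For $p,q\in\mathbb R^{D-1}$ put $f_{pq}=\sum_kp_kq_k/d_k$. Restricting the covector $p$ to the sphere gives $g_r^{-1}(p,p)=f_{pp}-f_{\theta p}^2/f_{\theta\theta}$. Lagrange's identity then yields
$$F\,g_r^{-1}=r^2\sum_{k<l}\frac{L_{kl}\otimes L_{kl}}{d_kd_l}.$$
Define operators on the sphere by
$$H_\omega(r)=\sum_{k<l}\frac{L_{kl}^2}{d_kd_l}+\omega^2\sum_k\frac{\theta_k^2}{d_k}.$$

**Lemma 7.** *For all $r,r'$ and $\omega$, we have $[H_\omega(r),H_\omega(r')]=0$.*

*Proof.* Write $d_k'=r'^2+e_k$. Two distinct operators $L_{kl}^2$ commute unless their indices together form a triple $\{k,l,n\}$. The part of $H_\omega(r)$ belonging to that triple is a multiple of
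$$d_nL_{kl}^2+d_kL_{ln}^2+d_lL_{nk}^2.$$
Replacing $r$ by $r'$ changes this expression by a multiple of the Casimir operator of the triple, which commutes with each term. So each triple contributes zero.

For the mixed terms, $L_{kl}$ annihilates $\theta_k^2+\theta_l^2$. Hence
$$\Big[\frac{L_{kl}^2}{d_kd_l},\ \sum_n\frac{\theta_n^2}{d_n'}\Big]=\frac{e_l-e_k}{d_kd_ld_k'd_l'}\,[L_{kl}^2,\theta_k^2].$$
This is symmetric in $r$ and $r'$, so the mixed terms cancel. ∎

In Sections 3–5, $D=2N+2\ge6$. The volume form is $U\,dt\,dr\,d\theta$. On functions with time dependence $e^{-i\omega t}$,
$$U\Box_g=\partial_rX\partial_r+\Pi r^2H_\omega(r)-w\,\mathcal K^2.\tag{5}$$

Fix $v$ satisfying (4), and write $B=B_v$, $V=V_v$. Let $\lambda\to\infty$, and choose integer vectors
$$m=\lambda v+O(1),\qquad n=\lambda v+O(1).$$
For scalar waves we will take $n=m$. All estimates below hold for large $\lambda$, uniformly for $\omega$ in a fixed bounded subset of $\mathbb C$.

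Consider functions on the sphere with angular dependence $e^{in\cdot\phi}$. On this space, the lowest eigenvalue of $-\Delta_{S^{2N}}$ is simple and is separated from the rest of the spectrum by at least $2\sum|n_j|$. Its normalized eigenfunction $S_0$ is a multiple of $\prod_j|z_j|^{|n_j|}e^{in_j\phi_j}$. The operator
$$\mathcal O_\omega=-\Delta_{S^{2N}}+\omega^2\sum_ke_k\theta_k^2$$
is a perturbation of norm $O(1)$. Applying the Riesz projection to $S_0$ gives an eigenfunction $S_\omega$ with a simple eigenvalue. It is holomorphic in $\omega$ and can be normalized so that $\langle S_\omega,S_0\rangle=1$ and $\|S_\omega\|\le2$.

We have $\mathcal O_\omega=-\lim_{r\to\infty}r^4(H_\omega(r)-\omega^2r^{-2})$. By Lemma 7 and simplicity,
$$-\Pi r^2H_\omega(r)S_\omega=P(r,\omega)S_\omega\quad\text{for all }r,$$
where $P$ is real for real $\omega$.

The function $S_0\prod_j(r^2+a_j^2)^{|n_j|/2}$ is a harmonic polynomial on flat space. So (5) with $\mu=\omega=0$ gives $P(r,0)=\Pi A_n^2+(\Pi A_n)'$. Pairing the eigenvalue equation with $S_0$ and using the symmetry of $H_0(r)$ gives
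$$P(r,\omega)=P(r,0)-\omega^2\langle US_\omega,S_0\rangle .$$

We study the radial equation
$$(XR')'=WR,\qquad W(r,\omega)=P(r,\omega)-w\,(\omega+B_m)^2.\tag{6}$$
For $n=m$, it says exactly that $\Box_g(e^{-i\omega t}RS_\omega)=0$. Since $U=r^{2N}+O(r^{2N-2})$ on $r\ge r_+$,
$$W=W_0-2\omega wB_m-\omega^2(r^{2N}+w)+\mathcal E,\qquad W_0=\Pi A_n^2+(\Pi A_n)'-wB_m^2.\tag{7}$$
The error $\mathcal E=O(r^{2N-2})$ is holomorphic in $\omega$ and real for real $\omega$. Cauchy's estimate therefore gives $\operatorname{Im}\mathcal E=O(r^{2N-2}|\operatorname{Im}\omega|)$.

We record two consequences. For $r$ bounded away from $r_+$,
$$W_0=\lambda^2V+O(\lambda r^{2N-2}).\tag{8}$$
For bounded $r>r_+$, uniformly up to the horizon,
$$\varpi:=\frac{\operatorname{Im}W}{\operatorname{Im}\omega}=-2w\,\big(\lambda B+O(1)\big).\tag{9}$$
For real $\omega$ we set $\varpi=\partial_\omega W$, which makes $\varpi$ continuous in $\omega$.

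## 4. Construction of growing modes

**Proposition 8.** *Assume (4). For every sufficiently large $\lambda$ there are $\omega$ with $\operatorname{Im}\omega>0$ and a nonzero solution of (6) such that*
$$R=(r-r_+)^{-i\Pi(r_+)(\omega+B_m(r_+))/X'(r_+)}\times(\text{analytic})\quad\text{near }r_+,\tag{10}$$
$$R\sim \mathrm{const}\cdot X^{-1/2}e^{i\omega r}\quad\text{as }r\to\infty.\tag{11}$$
*Moreover, $1\le\operatorname{Re}\omega\le C$ and $\operatorname{Im}\omega=O(\lambda^{-\infty})$.*

The proof deforms the problem to a small perturbation of a Dirichlet problem and applies the argument principle.

### Step 1. Wells and barriers

Choose $r_1>r_+$ so that $B>0$ on $[r_+,r_1]$. Choose $r_2>r_0$ so that $V\ge cr^{2N-2}$ on $[r_2,\infty)$. Put $I=[r_1,r_2]$.

At every zero of $B$ we have $V=\Pi A_v^2>0$. Hence $\{V\le0\}\cap I$ is the disjoint union of compact sets
$$\mathcal C_-\subset\{B<0\},\qquad \mathcal C_+\subset\{B>0\},$$
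and $r_0\in\mathcal C_-\subset(r_1,r_2)$.

Choose $\chi\in C_c^\infty((r_1,r_2)\cap\{B<0\})$ with $0\le\chi\le1$ and $\chi=1$ near $\mathcal C_-$. Choose a smooth function $Z\ge0$ that vanishes on $\operatorname{supp}\chi$ and satisfies $V+Z>0$ on $I\setminus\mathcal C_-$.

We use the standard *barrier estimate*. Suppose $(XR')'=qR$ on $I$. If $\kappa$ is real and $\kappa R$ vanishes at both endpoints, then
$$\int_I X|(\kappa R)'|^2+\operatorname{Re}q\,|\kappa R|^2=\int_IX\kappa'^2|R|^2 .$$
Iterate this with nested cutoffs. On compact subsets of a fixed open subset of $(r_1,r_2)$ on which $\operatorname{Re}q\ge c\lambda^2$, the $H^1$ norm of $R$ is then $O(\lambda^{-\infty})\|R\|_{L^2(I)}$. If $R$ satisfies Dirichlet conditions, the open set may be taken relatively open in $I$.

### Step 2. A Dirichlet problem

Let $L(\omega)=-\partial_rX\partial_r+W+\lambda^2Z$ on $I$, with Dirichlet conditions. For real $\omega$ it is self-adjoint, with simple eigenvalues $E_k(\omega)$.

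Take a fixed bump function $\chi_0$ supported close to $r_0$. For small $\eta\ge0$, let
$$u=\chi_0\exp\Big(i\lambda\int\sqrt{(-V-\eta)/X}\,dr\Big).$$
By (7) and (8), $\|(L(3)+\eta\lambda^2)u\|\le C_0\lambda\|u\|$, with $C_0$ independent of $\eta$ and $\lambda$. Taking $\eta=C_0/\lambda$ shows that $L(3)$ has an eigenvalue in $[-2C_0\lambda,0]$.

Put $c_0=\min_{\operatorname{supp}\chi}w|B|$ and $M=3+2C_0/c_0$. Suppose $\omega\in[0,M+3]$ and $|E_k(\omega)|\le2C_0\lambda$. By the barrier estimate, the normalized eigenfunction $\varphi_k$ has mass $O(\lambda^{-\infty})$ outside $\{\chi=1\}$. By (9),
$$E_k'(\omega)=\int_I\varpi|\varphi_k|^2\ge c_0\lambda.\tag{12}$$

Let $\Sigma$ be the set of $\omega\in[0,M+3]$ at which some $E_k$ vanishes. Inequality (12) has three consequences.

1. $\Sigma$ contains a point $\omega_0\in[3,M]$.
2. If $\omega\in[1,M+2]$ and $|E_k(\omega)|\le1$, then $\operatorname{dist}(\omega,\Sigma)\le|E_k(\omega)|$.
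3. $\Sigma$ has $O(\lambda)$ elements. Indeed, each $E_k$ vanishes at most once, and $E_k>0$ for $k>C\lambda$ because $W\ge-C\lambda^2$ on $I$.

By item 3 we can choose $\alpha_1\in[1,2]$ and $\alpha_2\in[M+1,M+2]$ at distance at least $c/\lambda$ from $\Sigma$. Let
$$\mathcal Q=\{\alpha_1\le\operatorname{Re}\omega\le\alpha_2,\ \ 0\le\operatorname{Im}\omega\le1\}.$$

### Step 3. The horizon and infinity

Let $\omega\in\mathcal Q$. For a solution of (6), put $J=XR'\overline R$, so that
$$J'=X|R'|^2+W|R|^2.\tag{13}$$

Let $R_H$ be the Frobenius solution (10) with leading coefficient $1$. Its exponent has nonnegative real part, and the other exponent is its negative. So $R_H$ exists and is holomorphic in $\omega$ near $\mathcal Q$.

For real $\omega$, $\operatorname{Im}J$ is constant and equals $-\Pi(r_+)(\omega+B_m(r_+))<0$. For $\operatorname{Im}\omega>0$, we have $J\to0$ at $r_+$, and $\operatorname{Im}W<0$ on $(r_+,r_1]$ by (9). In both cases $\operatorname{Im}J(r_1)<0$. Thus
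$$\zeta_1(\omega):=\frac{R_H}{XR_H'}(r_1)\quad\text{satisfies}\quad\operatorname{Im}\zeta_1>0.\tag{14}$$

At infinity, $u=X^{1/2}R$ solves $u''=(-\omega^2+O(r^{-2}))u$ for fixed $\lambda$. The Volterra equation gives a solution $R_\infty$ with $u\sim e^{i\omega r}$, continuous in $\omega\in\mathcal Q$ and holomorphic in the interior.

For real $\omega$ this solution has $\operatorname{Im}(\bar\omega J)=\omega^2$. For $\operatorname{Im}\omega>0$ it has $J\to0$ at infinity, while (7) and (8) give, on $[r_2,\infty)$,
$$\operatorname{Im}(\bar\omega W)=-\operatorname{Im}\omega\,\Big(W_0+|\omega|^2(r^{2N}+w)+O(r^{2N-2})\Big)<0 .$$
By (13), $\operatorname{Im}(\bar\omega J)$ is then strictly decreasing there. In both cases it is positive at $r_2$. Thus
$$\zeta_2(\omega):=-\frac{R_\infty}{XR_\infty'}(r_2)\quad\text{satisfies}\quad\operatorname{Im}(\omega\zeta_2)>0.\tag{15}$$

### Step 4. A homotopy

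For $\tau>0$ and $s\in[0,1]$, put $\zeta_k^s=s\zeta_k+(1-s)i\tau$. These still satisfy (14) and (15). Consider the problem
$$(XR')'=\big(W+(1-s)\lambda^2Z\big)R\ \text{ on }I,\qquad R=\zeta_1^sXR'\ \text{ at }r_1,\qquad R=-\zeta_2^sXR'\ \text{ at }r_2.\tag{16}$$

*Claim.* If (16) has a nonzero solution with $\omega\in\mathcal Q$, then $\operatorname{Im}\omega>0$ and $\operatorname{dist}(\omega,\Sigma)=O(\lambda^{-\infty})$, uniformly in $s$ and $\tau$.

To prove this, normalize $\|R\|_{L^2(I)}=1$. The boundary conditions give $\operatorname{Im}J(r_1)<0$ and $\operatorname{Im}(\bar\omega J(r_2))>0$. For real $\omega\in\mathcal Q$ this contradicts the constancy of $\operatorname{Im}J$. So $\operatorname{Im}\omega>0$, and
$$\frac{\operatorname{Re}J(r_2)}{\operatorname{Re}\omega}<\frac{\operatorname{Im}J(r_2)}{\operatorname{Im}\omega}<\int_I\varpi|R|^2.\tag{17}$$

Fix a compact neighbourhood $I_+\subset\{B>0\}$ of $\mathcal C_+\cup\{r_1\}$ in $I$, and a short interval $I_2=[r_2-\epsilon,r_2]\subset\{V>0\}$. Choose them so that $I_+$, $I_2$ and $\operatorname{supp}\chi$ are disjoint. Put
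$$M_-=\|\chi R\|^2,\qquad M_+=\int_{I_+}|R|^2,\qquad M_2=\int_{I_2}|R|^2.$$
The barrier estimate gives $M_-+M_++M_2=1+O(\lambda^{-\infty})$.

Let $\kappa\ge0$ equal $1$ on $I_2$ and be supported in a slightly larger interval on which $V>0$. Integrating $(\kappa\operatorname{Re}J)'$ and applying the barrier estimate on $\operatorname{supp}\kappa'$ gives
$$\operatorname{Re}J(r_2)\ge c\lambda^2M_2-O(\lambda^{-\infty}).$$
By (9), $\varpi\le-c\lambda$ on $I_+$ and $\varpi\le C\lambda$ on $I$. So (17) yields
$$c\lambda^2M_2+c\lambda M_+\le C\lambda(M_-+M_2)+O(\lambda^{-\infty}).$$
For large $\lambda$ this forces $M_-\ge c>0$.

Since $Z=0$ on $\operatorname{supp}\chi$, the barrier estimate on $\operatorname{supp}\chi'$ gives $\|L(\omega)(\chi R)\|=O(\lambda^{-\infty})$. On the other hand,
$$\operatorname{Im}\langle L(\omega)\chi R,\chi R\rangle=\operatorname{Im}\omega\int_I\varpi|\chi R|^2\ge c\lambda\operatorname{Im}\omega .$$
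Hence $\operatorname{Im}\omega=O(\lambda^{-\infty})$. Because $\partial_\omega W=O(\lambda)$ on $I$, we also have $\|L(\operatorname{Re}\omega)(\chi R)\|=O(\lambda^{-\infty})$. By self-adjointness, some $E_k(\operatorname{Re}\omega)$ is $O(\lambda^{-\infty})$. Item 2 of Step 2 now proves the claim.

### Step 5. Counting zeros

Solve the differential equation in (16) with $(R,XR')(r_1)=(\zeta_1^s,1)$, and put
$$\mathcal D_s(\omega)=(R+\zeta_2^sXR')(r_2).$$
This function is continuous on $[0,1]\times\mathcal Q$ and holomorphic in the interior of $\mathcal Q$. By the claim and the choice of $\alpha_1,\alpha_2$, it has no zero on $\partial\mathcal Q$ once $\lambda$ is large, for any $\tau>0$. So its number of zeros in $\mathcal Q$ is independent of $s$.

Fix such a $\lambda$ and take $s=0$. The function $\mathcal D_0$ is holomorphic in a full neighbourhood of $\omega_0$. As $\tau\to0$, it converges to the Dirichlet determinant of $L(\omega)$, which has an isolated zero at $\omega_0$. By Hurwitz's theorem, $\mathcal D_0$ has zeros $\omega_\tau\to\omega_0$. The corresponding solutions satisfy
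$$\operatorname{Im}\omega_\tau\int_I\varpi|R|^2=\operatorname{Im}J(r_2)-\operatorname{Im}J(r_1)=\tau\big(|XR'(r_2)|^2+1\big)>0 .$$
As $\tau\to0$, the integral converges to a positive number by (12). So $\omega_\tau$ lies in the interior of $\mathcal Q$ for small $\tau$.

Consequently $\mathcal D_1$ has a zero in the interior of $\mathcal Q$. At that zero, $R_H$ and $R_\infty$ are proportional. This proves Proposition 8. ∎

**Proof of Theorem 1(a).** Take $n=m$ and $\psi=e^{-i\omega t}RS_\omega$. In the coordinates (2),
$$e^{-i\omega t+im\cdot\phi}=e^{-i\omega\tilde t+im\cdot\tilde\phi}\exp\Big(i\int\frac{\Pi(\omega+B_m)}X\,dr\Big).$$
The last factor cancels the singular power in (10), so $\psi$ is smooth across the future horizon. It decays exponentially by (11). Modes with different $m$ are linearly independent. ∎

**Proof of Corollary 3.** Let $\check\psi$ be the image of a growing mode under the isometry $(t,\phi)\mapsto(-t,-\phi)$, and put $\delta=\operatorname{Im}\omega$. A solution $\psi$ with compactly supported data has compact support in each slice $\{t=\mathrm{const},\ r>r_+\}$. Hence
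$$\int_{\{t=\mathrm{const}\}}(\psi\nabla^t\check\psi-\check\psi\nabla^t\psi)\,U\,dr\,d\theta$$
is conserved. It is a nonzero linear functional of the data.

Here $U\nabla^t=-U\partial_t-w\mathcal K$. By (10) and (11), $(U+w)|R|$ is integrable in $r$. After integrating by parts in the $\phi_j$, the conserved quantity is therefore bounded in modulus by $Ce^{-\delta t}\sup(|\psi|+|\partial_t\psi|)$. ∎

## 5. The linearized Einstein equations

Relabel the spins so that $a_1=a_2=a$. Then $U(2)$ acts isometrically on $(z_1,z_2)$. Decoupled perturbations associated with such symmetries were found in [KLR, MS, OY]. We derive the equation we need directly.

Put
$$|z|^2=|z_1|^2+|z_2|^2,\qquad \rho^2=(r^2+a^2)|z|^2,\qquad u=z_2/z_1,\qquad \Xi=\partial_{\phi_1}+\partial_{\phi_2}.$$

**Lemma 9.** *Let $\psi=(z_1/|z|)^{q}\,\Psi$, where $q$ is an integer and $\Psi$ is $U(2)$-invariant. On $\{z_1\neq0\}$, the tensor $h=\rho^2\psi\,du\otimes du$ is transverse and traceless, and*
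$$\delta\mathrm{Ric}_g(h)=-\tfrac12\rho^2\Big(\Box_g\psi+\frac{4q}{\rho^2}\psi\Big)\,du\otimes du .$$

*Proof.* All inner products are complex bilinear. Let $\nu=\bar u/(1+|u|^2)$. The round metric on $S^3$ is $\alpha^2+\hat g$, where
$$\alpha=-i\,d\log(z_1/|z|)-i\nu\,du,\qquad \hat g=\frac{du\,d\bar u}{(1+|u|^2)^2}=du\,(d\nu+\nu^2du).$$
Thus $g=G+\rho^2\hat g$. Here $G$ is a quadratic form in $\alpha$ and the differentials of $U(2)$-invariant coordinates, with invariant coefficients.

Let $E$ be the complex vector field with $E\nu=1$ that annihilates $u$, $z_1/|z|$ and all invariant functions. Put $k=du$. Then
$$k^\sharp=2\rho^{-2}E,\qquad \mathcal L_E\alpha=-ik,\qquad \mathcal L_Eg=2k\,(\rho^2\nu k-i\,\Xi^\flat).$$
So $k$ is null. Its symmetric derivative $\mathsf H=\nabla k=\frac12\mathcal L_{k^\sharp}g$ is
$$\mathsf H=k\otimes\beta+\beta\otimes k,\qquad \beta=\nu k-d\log\rho-i\rho^{-2}\,\Xi^\flat .$$
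We have
$$\beta(E)=0,\qquad |\beta|^2=|d\log\rho|^2-\rho^{-4}|\Xi|^2,\qquad \mathcal L_E\beta=(1-\rho^{-2}|\Xi|^2)\,k.$$
It follows that $\operatorname{div}k=0$, $\nabla_{k^\sharp}k=0$, and
$$\nabla_{k^\sharp}\mathsf H=\mathcal L_{k^\sharp}\mathsf H-2\mathsf H^2=\big(4\rho^{-2}-4\rho^{-4}|\Xi|^2-2|\beta|^2\big)\,k\otimes k .$$

Write $f=\rho^2\psi$ and $f_a=\nabla_af$. Since $Ef=0$, the tensor $h=f\,k\otimes k$ is transverse and traceless, and $k^c\nabla_cf_a=-\mathsf H_a{}^cf_c=-\beta(\nabla f)k_a$. Therefore
$$\begin{aligned}\delta\mathrm{Ric}_{ab}&=\tfrac12\nabla^c(\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab})\\&=\nabla^c\Big(\tfrac12(f_ak_bk_c+f_bk_ak_c-f_ck_ak_b)+f\,\mathsf H_{ab}k_c\Big)\\&=-\tfrac12\big(\Box_gf+4\beta(\nabla f)\big)k_ak_b+f\,\nabla_{k^\sharp}\mathsf H_{ab}.\end{aligned}$$
Substituting $f=\rho^2\psi$ and $\Xi\psi=iq\psi$ gives
$$\delta\mathrm{Ric}=-\tfrac12\rho^2\Big(\Box_g\psi+\frac{4q}{\rho^2}\psi+2\Big[\Box_g\log\rho+\frac{2|\Xi|^2}{\rho^4}-\frac4{\rho^2}\Big]\psi\Big)\,k\otimes k .$$

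It remains to see that the square bracket vanishes. For $\mu=0$, $\rho$ is the radius in $\mathbb R^4$, so $\Box\log\rho=2\rho^{-2}$ and $|\Xi|^2=\rho^2$. By (5) and the formula for $g$, the $\mu$-dependent parts of the first two terms are
$$-\frac\mu U\,\partial_r\Big(\frac{r^2}{r^2+a^2}\Big)\qquad\text{and}\qquad\frac{2\mu ra^2}{U(r^2+a^2)^2},$$
and these cancel. ∎

**Proof of Theorem 1(b).** In (4), replace $(v_1,v_2)$ by $(v_1+v_2,0)$. This preserves $B_v$ and does not increase $A_v$. After a small perturbation we may assume $v_1\neq0$. We treat $v_1>0$. For $v_1<0$, replace $z_1,z_2$ by their conjugates and use the complex conjugate of Lemma 9.

Choose $m$ with $m_2=0$, and let $n=m-(2,0,\dots,0)$. The operator $\mathcal O_\omega$ commutes with $U(2)$. So $S_\omega$, like $S_0$, is $z_1^{n_1}$ times an invariant function. Take $\omega$ and $R$ from Proposition 8, and put
$$\psi=(z_1/|z|)^2\,e^{-i\omega t}RS_\omega .$$

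The $S^3$ directions of $g_r$ contribute $-m_1(m_1+2)\rho^{-2}\psi$ to $\Box_g\psi$. Since
$$m_1(m_1+2)-4m_1=n_1(n_1+2),\qquad \mathcal K\psi=-i(\omega+B_m)\psi,$$
the equation $(\Box_g+4m_1\rho^{-2})\psi=0$ is exactly (6). By Lemma 9,
$$h=(r^2+a^2)\,e^{-i\omega t}R(r)\,\frac{S_\omega(\theta)}{z_1^2}\,(z_1dz_2-z_2dz_1)^2$$
solves the linearized Einstein equations where $z_1\ne0$.

Because $n_1\ge2$, the function $S_\omega/z_1^2$ is smooth. So $h$ is a smooth solution on the whole exterior. The coordinate change (2) rotates $z_1$ and $z_2$ by the same phase, and therefore only multiplies $z_1dz_2-z_2dz_1$ by a phase. The total factor acquired by $h$ is that of a scalar mode with azimuthal numbers $m$. Thus (10) gives smoothness across the horizon, and (11) gives exponential decay.

Finally, let $\kappa\ge0$ be a $U(2)$-invariant function, compactly supported in the exterior, with $\kappa h\neq0$. The tensor $\kappa\bar h$ is divergence-free, so
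$$\int\kappa\,\bar h^{ab}(\mathcal L_Yg)_{ab}\,d\mathrm{vol}_g=0$$
for every vector field $Y$. But $\bar h^{ab}h_{ab}=|f|^2\,g^{-1}(du,d\bar u)^2$ is positive wherever $f\neq0$. Hence $h\neq\mathcal L_Yg$. The flow of $\Xi$ carries $\operatorname{Re}h$ to $\operatorname{Im}h$, so neither of these real solutions is pure gauge. ∎

## 6. Odd dimensions

Let $D=2N+1\ge5$. Regard $\Pi$ and $X$ as polynomials in $x=r^2$, and put $x_+=r_+^2$.

**Proof of Theorem 4.** Consider a nonzero null covector $-\omega\,dt+\xi\,dr+p\cdot d\theta$, with azimuthal momenta $m_j$. Define polynomials in $x$ by
$$K=\Pi\,(\omega+B_m),\qquad Q=\Pi^2\big(f_{\theta\theta}(f_{pp}-\omega^2)-f_{\theta p}^2\big),\qquad \Lambda=\frac{K^2+xQ}{\Pi}.$$
To see that $\Lambda$ is a polynomial, note that for distinct spins
$$Q(-a_j^2)=m_j^2\,\Pi'(-a_j^2)^2,\qquad K(-a_j^2)=-a_jm_j\,\Pi'(-a_j^2).$$
The general case follows by continuity. We have $\deg Q\le2N-1$, and the coefficient of $x^{2N-1}$ is $-\omega^2$. Hence $\deg\Lambda\le N-1$.

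The proof of Lemma 7 applies equally to Poisson brackets. So the coefficients of $Q$, and hence those of $\Lambda$, are conserved along null geodesics. By (1), the Hamiltonian flow of $Ug^{-1}$ satisfies
$$\dot r^2=4\mathcal R,\qquad \ddot r=2\partial_r\mathcal R,\qquad \mathcal R=K^2-X\Lambda=x(\mu\Lambda-Q).$$

*Interlacing.* We claim that
$$Q=(e-\omega^2x)\prod_{j=1}^{2N-2}(x+b_j),\qquad \Lambda=\ell\prod_{k=1}^{N-1}(x+c_k),\tag{18}$$
where $e\in\mathbb R$, $\ell\ge0$, and
$$0\le c_1\le b_1\le b_2\le c_2\le b_3\le b_4\le\dots\le c_{N-1}\le b_{2N-3}\le b_{2N-2}\le\max_ja_j^2 .$$
By compactness, it suffices to prove this for generic spins $0<a_1<\dots<a_N$ and generic $(\theta,p,\omega)$.

In that case $Q>0$ at each $-a_j^2$. Each gap $(-a_{j+1}^2,-a_j^2)$ contains a zero of $f_{\theta\theta}$, and at that zero $Q=-\Pi^2f_{\theta p}^2<0$. So $Q$ has two roots $-b_{2j}<-b_{2j-1}$ in each gap. By the degree bound it has no other roots there, and it is negative between the two.

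Between these two roots, and also at $x=0$, we have $\Pi\Lambda=K^2+xQ>0$. The sign of $\Pi$ on the $j$-th gap is $(-1)^j$. So $\Lambda$ changes sign $N-1$ times in the stated positions, and $\Lambda(0)>0$. This proves (18).

*The radial motion.* If $\ell=0$, then $\mathcal R=K^2=-xQ$. A positive zero would be a double zero, which by (18) forces $Q\equiv0$. The covector would then vanish. So in this case $\mathcal R>0$ on the exterior and there is no bounded orbit.

Now let $\ell>0$ and $\Phi=Q/\Lambda$, so that $\mathcal R=x\Lambda(\mu-\Phi)$. Since $\mathcal R(x_+)=K(x_+)^2\ge0$,
$$\Phi(x_+)\le\mu.\tag{19}$$
We work on the interval where $x>0$ and $e-\omega^2x>0$. Pair $c_1$ with $b_1$, and $c_k$ with $b_{2k-2}$ for $k\ge2$. This gives
$$\frac{\Phi'}\Phi=\int_0^\infty\frac{\sigma(s)\,ds}{(x+s)^2}-\frac{\omega^2}{e-\omega^2x},$$
where $\sigma$ is a bounded step function with $(s-b_1)\sigma(s)\ge0$, and $\sigma=N-1>0$ for large $s$. For $\Gamma=(x+b_1)^2\Phi'/\Phi$ we obtain
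$$\frac{\Gamma'}{x+b_1}=2\int_0^\infty\frac{(s-b_1)\sigma(s)}{(x+s)^3}\,ds-\frac{2\omega^2}{e-\omega^2x}-\frac{\omega^4(x+b_1)}{(e-\omega^2x)^2}.$$
The right-hand side is strictly decreasing in $x$. So if $\Gamma(x_*)=0$ and $\Gamma'(x_*)\ge0$, then $\Gamma'>0$ and $\Gamma<0$ on $(0,x_*)$. Equivalently:

> $(*)$ If $\Phi(x_*)>0$, $\Phi'(x_*)=0$ and $\Phi''(x_*)\ge0$, then $\Phi$ is strictly decreasing on $(0,x_*)$.

Suppose the closure of the $x$-range of a bounded orbit is $[x_1,x_2]$, with $x_+<x_1<x_2$. Then $0<\Phi\le\mu$ there, with $\Phi=\mu$ at both ends. Applying $(*)$ at an interior minimum gives $\Phi(x_+)>\Phi(x_1)=\mu$, which contradicts (19).

So the orbit has constant $x=x_*$, where $\Phi=\mu$ and $\Phi'=0$. By $(*)$ and (19), $\Phi''(x_*)<0$. Hence $\partial_r^2\mathcal R>0$ there, and the equilibrium is hyperbolic.

Finally, suppose (E) holds, and take $v$ from Lemma 6. At a point where $v\cdot d\phi$ is timelike, choose $\xi\neq0$ so that $v\cdot d\phi+\xi\,dr$ is null. By (3), the resulting geodesic has $\mathcal R\le-XV_v$. Since $B_v(r_+)=0$, this bound is negative just outside $r_+$. It is also negative for large $r$. The orbit is therefore bounded with nonconstant $r$, a contradiction. ∎

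**Proof of Proposition 5.** By conjugation we may assume $\omega>0$. Here $X=(x-x_+)(x-x_-)$ with $0\le x_-<x_+$. Expanding in angular eigenfunctions gives the radial equation [FS, P]
$$4X(XR_x)_x+\mathcal PR=0,\qquad \mathcal P=\frac{K^2-C^2X}{x}-\lambda_0X,$$
where $C=a_1a_2\omega-a_2m_1-a_1m_2$ and $\lambda_0$ is real. The function $\mathcal P$ is a real cubic with leading coefficient $\omega^2$. Also $\mathcal P(x_-)\ge0$: it equals $K(x_-)^2/x_-$ if $x_->0$, and $x_+C^2$ if $x_-=0$.

A nonzero outgoing mode has the form $R=(x-x_+)^{i\eta}\times(\text{analytic})$ near $x_+$, with $\eta$ real. At infinity it satisfies $R\sim c\,x^{-3/4}e^{i\omega\sqrt x}$ with $c\ne0$.

Continue $R$ through the upper half $x$-plane. The flux $\mathcal J=\operatorname{Im}(XR_x\overline R)$ is constant on each component of $\mathbb R\setminus\{x_\pm\}$. It is positive on $(x_+,\infty)$, by the behaviour at infinity. On both sides of $x_+$ it is a positive multiple of $\eta$. So it is also positive on $(x_-,x_+)$.

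The exponents at $x_-$ are $\pm i\eta_-$ with $\eta_-\ge0$. Put $\varkappa=x_+-x_-$.

- If $\eta_->0$, let $c_\pm$ be the coefficients of $(x-x_-)^{\pm i\eta_-}$. To the right of $x_-$ we have $\mathcal J=\varkappa\eta_-(|c_-|^2-|c_+|^2)$. To the left we have $\mathcal J=\varkappa\eta_-(e^{2\pi\eta_-}|c_-|^2-e^{-2\pi\eta_-}|c_+|^2)$.
- If $\eta_-=0$, then $R\sim c_0+c_1\log(x-x_-)$. Passing to the left increases $\mathcal J$ by $\pi\varkappa|c_1|^2$.

In both cases $\mathcal J>0$ on $(-\infty,x_-)$. However, in the variable $r=\sqrt x$, infinity is an irregular singular point of rank one, so the outgoing asymptotics remain valid for $0\le\arg x\le\pi$ [O, Ch. 7]. Thus $R$ and $R_x$ decay like a power of $|x|$ times $e^{-\omega\sqrt{|x|}}$ as $x\to-\infty$. This gives $\mathcal J=0$ there, a contradiction. ∎
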